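# The de Almeida–Thouless line is the exact phase boundary in vector spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the infinite-range spin glass with $m$-component spins in a Gaussian random field. Sharma and Young used replicas to find the line on which its replica symmetric solution becomes locally unstable. We prove that this line is the true phase boundary for every $m$. The main step is to show that the self-overlap stays isotropic at all temperatures. It follows that the free energy, including in the spin glass phase, is given by a Parisi formula with a single scalar order parameter function. We also prove that the line is monotonic, and determine exactly when the replica symmetric ground state energy is correct.

## I. INTRODUCTION

In a field, the replica symmetric (RS) solution of the Sherrington–Kirkpatrick model [1] is unstable below the line found by de Almeida and Thouless [2] (AT). Sharma and Young [3] (hereafter SY) showed that $m$-component spins also have an AT line if the field is random in direction, and computed it for Gaussian fields. Their calculation uses replicas and tests only small fluctuations about an isotropic saddle point. It does not exclude an earlier discontinuous transition, or a saddle point which breaks rotational symmetry.

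For Ising spins the question has since been settled, starting from the Parisi formula [4,5]. Toninelli [6] proved that the RS solution fails below the AT line. Its validity up to the line was proved by W.-K. Chen [7] for Gaussian fields, by Kim [8] for several species in Gaussian fields, and by Lopatto [9] for a uniform field.

For $m>1$, Panchenko [10], following work of Bovier and Klimovsky [11], expressed the free energy as a supremum over the self-overlap matrix of an infimum over matrix-valued paths. In Potts and other permutation-invariant models the paths can be taken symmetric, provided the self-overlap is constrained or a term is added to the Hamiltonian to control it [12,13]. This proviso matters: Mourrat [14] proved that the unmodified Potts glass with at least 58 colors breaks its symmetry. Anisotropy is a real competitor for vector spins too. Confining all spins to a fixed cone costs an entropy of order $m$ per spin, but adds a term of order $m^2/T^2$ to the logarithm of the annealed partition function per spin. For large $m$, therefore, the annealed bound is not sharp even well above the transition. As far as we know, the phase boundary has not been established for $m>1$.

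Here we solve the unmodified model at every temperature and field, and deduce that the SY line is exact. The Hamiltonian is

$$
\mathcal H=-\sum_{i<j}J_{ij}\,S_i\cdot S_j-\sum_i h_i\cdot S_i,\qquad S_i\in\mathbb R^m,\quad |S_i|^2=m. \tag{1}
$$

The $J_{ij}$ and the components of the $h_i$ are independent centered Gaussians with variances $J^2/(N-1)$ and $h^2$ respectively. We set $J=1$ and $\beta=1/T$. Thermal and disorder averages are written $\langle\cdots\rangle$ and $[\cdots]_{\rm av}$. Each spin is integrated with the uniform probability measure $dS$, and $F_N=N^{-1}[\ln Z]_{\rm av}$.

The overlap of two replicas is the $m\times m$ matrix

$$
R_{12}=\frac1N\sum_i S_i^1(S_i^2)^{\mathsf T}, \tag{2}
$$

and $R_{11}$ is the self-overlap. For matrices, $A\cdot B={\rm tr}\,AB^{\mathsf T}$ and $\|A\|^2=A\cdot A$. The spin glass susceptibility is

$$
\chi_{SG}=\frac1{Nm}\sum_{i,j}\big[\|\chi_{ij}\|^2\big]_{\rm av},\qquad \chi_{ij}=\langle S_iS_j^{\mathsf T}\rangle-\langle S_i\rangle\langle S_j\rangle^{\mathsf T}. \tag{3}
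$$

Let $\phi(x)=\ln\int e^{x\cdot S}dS$. Writing $\Delta$ for the Laplacian and $\nabla^2$ for the Hessian, the fixed spin length gives

$$
\Delta\phi+|\nabla\phi|^2=m. \tag{4}
$$

With $[\cdots]_z$ an average over a standard Gaussian vector $z\in\mathbb R^m$, define

$$
\hat q(v)=\frac1m\big[|\nabla\phi(\sqrt v z)|^2\big]_z,\qquad \hat\chi(v)=\frac1m\big[\|\nabla^2\phi(\sqrt v z)\|^2\big]_z. \tag{5}
$$

Let $q$ be the largest solution of $q=\hat q(v)$ with $v=\beta^2(q+h^2)$. The RS solution is

$$
F_{RS}=[\phi(\sqrt v z)]_z+\frac{m\beta^2}{4}(1-q)^2,\qquad \chi_{SG}^0=\hat\chi(v), \tag{6}
$$

and the stability condition of SY is

$$
\beta^2\chi_{SG}^0\le1. \tag{7}
$$

Finally, let $\zeta$ be the distribution function of a probability measure on $[0,1]$, with $\zeta(t)=0$ for $t<0$. Solve

$$
\partial_t\Phi+\frac{\beta^2}{2}\left(\Delta\Phi+\zeta(t)|\nabla\Phi|^2\right)=0,\qquad \Phi(1,x)=\phi(x), \tag{8}
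$$

and put

$$
\mathcal P(\zeta)=V_0(\zeta)-\frac{m\beta^2}{2}\int_0^1t\,\zeta(t)\,dt,\qquad V_0(\zeta)=\Phi(-h^2,0). \tag{9}
$$

We prove the following for all $m\ge1$, $T>0$ and $h\ge0$.

**(A) Free energy.** The self-overlap is isotropic, $[\langle\|R_{11}-I\|^2\rangle]_{\rm av}\to0$, and

$$
F\equiv\lim_{N\to\infty}F_N=\min_\zeta\mathcal P(\zeta). \tag{10}
$$

**(B) Phase boundary.** If Eq. (7) holds, then $F=F_{RS}$, $[\langle\|R_{12}-qI\|^2\rangle]_{\rm av}\to0$ and $\chi_{SG}/N\to0$. If it fails, then $F<F_{RS}$, no minimizer in Eq. (10) is a point mass, and $\liminf\chi_{SG}/N>0$.

**(C) Shape of the line and ground state.** Equation (7) always holds for $T\ge1$. For $T<1$ it holds exactly when $h\ge h_{AT}(T)$, where $h_{AT}$ is positive and strictly decreasing. The ground state energy per spin satisfies

$$
e\equiv\lim_{N\to\infty}\frac1N[\min\mathcal H]_{\rm av}\ \ge\ -\sqrt{2m(1+h^2)}\;\frac{\Gamma(\frac{m+1}2)}{\Gamma(\frac m2)}, \tag{11}
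$$

with equality if and only if $m\ge3$ and $h^2\ge1/(m-2)$.

In particular, the zero-field transition is at $T_c=J$ for every $m$.

Section II obtains the lower bound in Eq. (10) from known theorems. Section III, which contains the main new argument, gives the upper bound. We prove (B) in Sec. IV and (C) in Sec. V, and conclude in Sec. VI. Three appendices supply the technical steps.

## II. THE LOWER BOUND ON THE FREE ENERGY

We first recall the results we need. Let $G(u)$, $0\le u<1$, be a bounded nondecreasing path of positive semidefinite matrices. Suppose first that it equals $G_l$ on $[u_l,u_{l+1})$, where $0=u_0<\dots<u_{K+1}=1$. Let $\omega_\alpha$ be the weights of the Ruelle cascade with parameters $u_1,\dots,u_K$ [15]. Let $z_i(\alpha)\in\mathbb R^m$ be centered Gaussian fields, independent for different $i$, with covariance $G_{\alpha\wedge\alpha'}$, where $\alpha\wedge\alpha'$ is the level of the last common ancestor. With $\mathcal H_J$ the exchange part of Eq. (1), define

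$$
\hat F(G)=\lim_{N\to\infty}\frac1N\Big[\ln\sum_\alpha\omega_\alpha\int\prod_i dS_i\; e^{-\beta\mathcal H_J-\frac{N\beta^2}{4}\|R_{11}\|^2+\sum_i\left(\beta z_i(\alpha)\cdot S_i-\frac{\beta^2}{2}S_i^{\mathsf T}G_KS_i\right)}\Big]_{\rm av}.
$$

Let $\Psi(G)$ be the same expression without the first two terms in the exponent. Both functionals are Lipschitz in $L^1$, and so extend to general paths.

H.-B. Chen and Mourrat [16, Prop. 8.1] proved that the limit exists and that

$$
\hat F(G)=\inf_\pi\Big\{\Psi(G+\pi)+\frac{\beta^2}{4}\int_0^1\|\pi(u)\|^2du\Big\}, \tag{12}
$$

where $\pi$ runs over nondecreasing positive semidefinite paths with $\|\pi\|\le m$. H.-B. Chen and Issa [17, Thm. 1.3] proved that there is exactly one minimizer for a class of strictly increasing $G$. The class contains $G=gI$ whenever $g$ is bounded and right-continuous, $g(0)=0$, and $g(u)-cu$ is nondecreasing for some $c>0$.

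(These papers use the opposite sign. Their variables are $\sigma=S/\sqrt m$, $\xi(a)=m^2\|a\|^2/2$, $t=\beta^2/2$, $q=m\beta^2G/2$ and $p=\pi/m$. The covariance of $\mathcal H_J$ differs from their $N\|R_{12}\|^2/2$ by a uniformly bounded amount, which does not affect the limit.)

Consider scalar paths. If $g=h^2+p$ with $0\le p\le1$, and $\zeta$ is the distribution function of $p(u)$ for uniform $u$, the cascade recursion [15, Thm. 2.9] and Eq. (4) give

$$
\Psi(gI)=V_0(\zeta)-\frac{m\beta^2}{2}(1+h^2).
$$

For any bounded paths $0\le g\le\tilde g$, Eq. (A1), used on a long enough time interval, gives

$$
0\le\Psi(gI)-\Psi(\tilde gI)\le\frac{m\beta^2}{2}\int_0^1(\tilde g-g)\,du.
$$

It follows that

$$
\min_\zeta\mathcal P(\zeta)=\inf_g\Big\{\Psi(gI)+\frac{m\beta^2}{4}\Big(1+2h^2+\int_0^1(g-h^2)^2du\Big)\Big\}, \tag{13}
$$

where $g\ge0$ is any bounded nondecreasing function. Indeed, the bracket equals $\mathcal P(\zeta)$ when $h^2\le g\le1+h^2$. Truncating $g$ to this range cannot increase it, because $p^2-1\ge2(p-1)$. The minimum exists because $\mathcal P$ is continuous on a compact subset of $L^1$.

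We now use the symmetry argument of Refs. [12,13]. Take $g_\epsilon(u)=h^2\min(u/\epsilon,1)+\epsilon u$. For $G=g_\epsilon I$, Eq. (12) is invariant under $\pi\to O\pi O^{\mathsf T}$ for every orthogonal $O$. Its unique minimizer is therefore a multiple of $I$. Letting $\epsilon\to0$ and using Eq. (13), we find

$$
\hat F(h^2I)+\frac{m\beta^2}{4}(1+2h^2)\ge\min_\zeta\mathcal P(\zeta).
$$

For $G=h^2I$ the cascade field is simply the random field of Eq. (1). Moreover $\|R_{11}\|^2\ge m$, since ${\rm tr}\,R_{11}=m$. Hence the left side is at most $\liminf F_N$, and

$$
\liminf_{N\to\infty}F_N\ge\min_\zeta\mathcal P(\zeta). \tag{14}
$$

## III. THE UPPER BOUND ON THE FREE ENERGY

It remains to show that configurations with an anisotropic self-overlap cannot do better. For later use, we allow the $h_i$ in this section to have any covariance matrix $C$ with ${\rm tr}\,C=mh^2$.

### A. A bound at fixed self-overlap

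Fix a positive semidefinite $Q$ with trace $m$. Let $Z_{Q,\epsilon}$ be the partition function restricted to $\|R_{11}-Q\|\le\epsilon$. Choose axes in which

$$
Q+C={\rm diag}(1-t_1,\dots,1-t_m).
$$

Then $t_k\le1$ and $\sum_kt_k=-mh^2$.

Our trial order parameter switches on the $k$th spin component at time $t_k$. With $x_+=\max(x,0)$, put

$$
G(t)={\rm diag}\big((t-t_k)_+\big),\qquad \gamma(t)=G(t)-C,\qquad D(t)=\sum_k(t-t_k)_+,
$$

so that $\gamma(1)=Q$. The corresponding Parisi equation is

$$
\partial_t\Phi+\frac{\beta^2}{2}\sum_{k:\,t_k\le t}\left(\partial_k^2\Phi+\zeta(t)(\partial_k\Phi)^2\right)=0,\qquad\Phi(1,x)=\phi(x). \tag{15}
$$

Write $V(\mathbf t,\zeta)=\Phi(\min_kt_k,0)$. This equals $V_0(\zeta)$ when all the $t_k$ are equal.

We apply Guerra's interpolation [4]. Suppose first that $\zeta$ has atoms exactly at $q_0<\dots<q_K=1$. Take the cascade with $u_l=\zeta(q_{l-1})$ and $G_l=G(q_l)$, and let

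$$
\varphi(s)=\frac1N\Big[\ln\sum_\alpha\omega_\alpha\int_{\|R_{11}-Q\|\le\epsilon}\prod_idS_i\;e^{-\beta\sqrt s\,\mathcal H+\beta\sqrt{1-s}\sum_iz_i(\alpha)\cdot S_i}\Big]_{\rm av}.
$$

The covariance of $\mathcal H$ is $N(\frac12\|R_{12}\|^2+C\cdot R_{12})+O(1)$. Gaussian integration by parts therefore gives

$$
\varphi'(s)=\frac{\beta^2}{4}\Big[\big\langle\|R_{11}-Q\|^2-\|R_{12}-\gamma(q_{\alpha\wedge\alpha'})\|^2-\|Q\|^2+\|\gamma(q_{\alpha\wedge\alpha'})\|^2\big\rangle\Big]_{\rm av}+O(1/N).
$$

By the invariance property of the cascade [15, Thm. 4.4], $q_{\alpha\wedge\alpha'}$ has law $d\zeta$ in this average. The last two terms thus contribute $-\frac{\beta^2}{4}\int_0^1\zeta\,d\|\gamma\|^2$. Dropping the constraint at $s=0$ gives $\varphi(0)\le V(\mathbf t,\zeta)$. Hence

$$
\frac1N[\ln Z_{Q,\epsilon}]_{\rm av}\le V(\mathbf t,\zeta)-\frac{\beta^2}{2}\int_0^1\zeta(t)\Big(D(t)-\sum_{k:\,t_k\le t}C_{kk}\Big)dt+\frac{\beta^2\epsilon^2}{4}+O(1/N). \tag{16}
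$$

The error is uniform in $\zeta$, so Eq. (16) holds for every $\zeta$ by continuity.

### B. Comparison with the isotropic solution

Given $\zeta$, define

$$
\zeta_Q(t)=\zeta(t)\,\frac{m(t+h^2)}{D(t)},\qquad0\le t\le1, \tag{17}
$$

with $\zeta_Q=\zeta$ if the $t_k$ are all equal. The ratio equals $1-\sum_k(t_k-t)_+/D(t)$, which is nondecreasing and equals 1 at $t=1$. So $\zeta_Q$ is a distribution function, and $\zeta_Q\le\zeta$. Consequently

$$
\zeta_Q\Big(D-\sum_{k:\,t_k\le t}C_{kk}\Big)\ge m(t+h^2)\zeta-mh^2\zeta=mt\zeta. \tag{18}
$$

The central inequality of this paper is

$$
V(\mathbf t,\zeta_Q)<V_0(\zeta)\quad\text{unless all the }t_k\text{ are equal}. \tag{19}
$$

To prove it, we bring the starting times together while holding the product $\zeta D$ fixed. Let $\theta_*=D(-h^2)>0$. For $0<\theta\le\theta_*$, define $a\le-h^2\le b$ by

$$
\sum_k(a-t_k)_+=\theta=\sum_k(t_k-b)_+,
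$$

and for $\theta=0$ take $a=\min t_k$ and $b=\max t_k$. Let $t_k(\theta)$ be the point of $[a,b]$ nearest to $t_k$. These times still sum to $-mh^2$. The corresponding function $D_\theta$ equals $D-\theta$ on $[a,b]$ and $m(t+h^2)$ for $t\ge b$. Put

$$
\zeta_\theta=\zeta\,\frac{m(t+h^2)}{D_\theta},\qquad V(\theta)=V(\mathbf t(\theta),\zeta_\theta).
$$

Then $V(\theta)$ is continuous, with $V(0)=V(\mathbf t,\zeta_Q)$ and $V(\theta_*)=V_0(\zeta)$.

Fix $\theta<\theta_*$, and let $\Phi$ solve Eq. (15) with parameters $\mathbf t(\theta)$ and $\zeta_\theta$. Introduce the local field process $X_t$, whose $k$th component is zero until time $t_k(\theta)$ and afterwards obeys

$$
dX^k_t=\beta^2\zeta_\theta(t)\,\partial_k\Phi(t,X_t)\,dt+\beta\,dW^k_t. \tag{20}
$$

Here $W$ is a standard Brownian motion, and we write $\mathbb E$ for averages over it.

On the span of the components already switched on, $\Phi(t,\cdot)$ is rotationally invariant. There we can write $\nabla\Phi=w(t,|x|^2)\,x$. Let $Y_t=|X_t|^2$. Since the $k$th component of $X$ vanishes at its starting time, $\partial_k^2\Phi=w$ at that time.

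As $\theta$ increases, the starting times equal to $a$ advance with total speed 1, and those equal to $b$ retreat with total speed 1. Also $\partial_\theta\zeta_\theta$ equals $\zeta_\theta/D_\theta$ on $(a,b)$ and vanishes elsewhere. The variation formula (A2) then gives the right derivative

$$
\frac{2}{\beta^2}\frac{dV}{d\theta}=\mathbb E\,w(b,Y_b)-w(a,0)+\int_a^b\frac{\zeta_\theta(t)}{D_\theta(t)}\,\mathbb E\big[Y_t\,w(t,Y_t)^2\big]\,dt. \tag{21}
$$

In Appendix B we show that the right side is strictly positive, by comparing $X$ with a diffusion which has two extra components. So $V(\theta)$ is strictly increasing, which proves Eq. (19).

### C. Proof of (A)

Let $\zeta$ minimize $\mathcal P$, and use $\zeta_Q$ in Eq. (16). By Eqs. (18) and (19),

$$
\limsup_{N\to\infty}\frac1N[\ln Z_{Q,\epsilon}]_{\rm av}\le\min\mathcal P-\delta(Q)+\frac{\beta^2\epsilon^2}{4}, \tag{22}
$$

where $\delta(Q)=V_0(\zeta)-V(\mathbf t,\zeta_Q)\ge0$.

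Cover the compact set of possible $Q$ by finitely many balls of radius $\epsilon$. By Gaussian concentration [15, Thm. 1.2], each $\ln Z_{Q,\epsilon}$ fluctuates by $O(\sqrt N)$. Letting $\epsilon\to0$, we get

$$
\limsup_{N\to\infty}F_N\le\min\mathcal P\qquad\text{for every }C\text{ with }{\rm tr}\,C=mh^2. \tag{23}
$$

For $C=h^2I$, this and Eq. (14) give Eq. (10).

In that case $\delta(Q)>0$ for all $Q\ne I$. Any compact set of $Q$ not containing $I$ can be covered by finitely many balls with $\beta^2\epsilon^2/4<\delta(Q)$. By Eq. (22) and concentration, each ball has exponentially small Gibbs weight with probability tending to one. This completes the proof of (A).

## IV. THE AT LINE

### A. The free energy

With Eq. (10) established, we can follow W.-K. Chen's argument for Ising spins [7]. The extra ingredient for general $m$ is that $\|\nabla^2\phi(x)\|^2$ decreases with $|x|$, which is shown in Appendix C.

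For a point mass at $p$, Eq. (9) is Eq. (6) with $q$ replaced by $p$. Its derivative in $p$ is

$$
\frac{m\beta^2}{2}\big(p-\hat q(\beta^2(p+h^2))\big).
$$

By Appendix C, this is negative for $0<p<q$ and positive for $p>q$. So $F_{RS}$ is the minimum of $\mathcal P$ over point masses.

Let $\zeta_0$ correspond to the point mass at $q$. Let $\Phi$ and $X$ be the associated isotropic solution and process, and put $\kappa(t)=m^{-1}\mathbb E|\nabla\Phi(t,X_t)|^2$. By Eq. (A2), the derivative of $\mathcal P$ at $\zeta_0$ in the direction of another $\zeta$ is

$$
\frac{m\beta^2}{2}\int_0^1(\zeta-\zeta_0)\big(\kappa(t)-t\big)\,dt. \tag{24}
$$

Since $\nabla\Phi(t,X_t)$ is a martingale, $\kappa'(t)=\beta^2m^{-1}\mathbb E\|\nabla^2\Phi(t,X_t)\|^2$, which is continuous. In particular, $\kappa(q)=q$ and $\kappa'(q)=\beta^2\chi^0_{SG}$.

We claim that $\kappa'(t)\le\kappa'(q)$ for all $t$. For $t<q$, the matrix $\nabla^2\Phi(t,X_t)$ is a conditional mean of $\nabla^2\phi(X_q)$, so the claim follows from Jensen's inequality.

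For $t>q$, Eq. (4) gives $\nabla\Phi=\nabla\phi$. Given $X_q$, the law of $X_t$ is then the Gaussian with mean $X_q$ and variance $\beta^2(t-q)$ per component, reweighted by $e^{\phi}$. Since $e^\phi$ increases with $|x|$ while $\|\nabla^2\phi\|^2$ decreases, the reweighting lowers the mean of the latter. Therefore

$$
\kappa'(t)\le\beta^2\hat\chi\big(\beta^2(t+h^2)\big)\le\kappa'(q).
$$

If Eq. (7) holds, it follows that $\kappa(t)-t$ is nonnegative for $t<q$ and nonpositive for $t>q$. The same is true of $\zeta-\zeta_0$, so Eq. (24) is nonnegative. As $\mathcal P$ is convex (Appendix A), $\zeta_0$ is a global minimizer and $F=F_{RS}$.

If Eq. (7) fails, then $\kappa(t)>t$ just above $q$. Equation (24) is then negative for a point mass slightly above $q$. Hence $F<F_{RS}$, and no point mass is a minimizer.

### B. The overlap

We use the standard differentiability argument [18]. Restoring $J$ by scaling, Eqs. (10) and (13) become

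$$
F(J,h)=\min_g\Big\{\Psi(gI)+\frac{m\beta^2}{4}\Big(J^2+2h^2+J^{-2}\int_0^1(g-h^2)^2du\Big)\Big\}.
$$

The function $F$ is convex in $(J,h)$, being a limit of convex functions. Freezing $g$ at a minimizer gives a smooth upper bound which touches it. So $F$ is differentiable, its derivatives are those of the bound, and the derivatives of $F_N$ converge to them.

Integration by parts gives

$$
\frac{\partial F_N}{\partial J^2}=\frac{\beta^2N}{4(N-1)}\big[\langle\|R_{11}\|^2-\|R_{12}\|^2\rangle\big]_{\rm av},\qquad\frac{\partial F_N}{\partial h^2}=\frac{\beta^2}{2}\big[\langle m-{\rm tr}\,R_{12}\rangle\big]_{\rm av}.
$$

We know from (A) that $R_{11}\to I$, and by symmetry $[\langle R_{12}\rangle]_{\rm av}$ is a multiple of $I$. For any minimizer $\zeta$ we therefore have

$$
[\langle\|R_{12}\|^2\rangle]_{\rm av}\to m\int t^2d\zeta,\qquad[\langle R_{12}\rangle]_{\rm av}\to I\int t\,d\zeta, \tag{25}
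$$

where the second limit requires $h>0$.

When Eq. (7) holds, Eq. (25) gives $[\langle\|R_{12}-qI\|^2\rangle]_{\rm av}\to0$. For $h=0$ only the first limit is needed, because Eq. (7) then forces $q=0$ (Sec. V).

### C. The spin glass susceptibility

With $\tau_{12}={\rm tr}\,R_{12}$, Eq. (3) reads

$$
\frac{\chi_{SG}}{N}=\frac1m\big[\langle\tau_{12}^2-2\tau_{12}\tau_{13}+\tau_{12}\tau_{34}\rangle\big]_{\rm av}.
$$

This tends to zero when Eq. (7) holds.

Now suppose that Eq. (7) fails. By the Cauchy–Schwarz inequality,

$$
\big[\langle\|R_{12}\|^2-R_{12}\cdot R_{13}\rangle\big]_{\rm av}=\frac1{N^2}\sum_{i,j}\big[\langle S_i\cdot S_j\rangle\,{\rm tr}\,\chi_{ij}\big]_{\rm av}\le m^2\Big(\frac{\chi_{SG}}N\Big)^{1/2}. \tag{26}
$$

If $h=0$, then $\langle S_i\rangle=0$, and the left side tends to $m\int t^2d\zeta>0$.

If $h>0$, we derive an identity of Ghirlanda–Guerra type [19]. Write $h_i=h\eta_i$, fix spin components $k$ and $l$, and let $A=N^{-1}\sum_iS_i^k\eta_i^l$. Adding $-\epsilon NA$ to $\mathcal H$ produces Gaussian fields with ${\rm tr}\,C=mh^2+2\epsilon h\delta_{kl}+\epsilon^2$. By Eq. (23) and the differentiability of $F$, there is a constant $\bar A$ such that, for either sign of $\epsilon$,

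$$
\limsup_{N\to\infty}\frac1N\big[\ln\langle e^{\beta N\epsilon(A-\bar A)}\rangle\big]_{\rm av}\le o(\epsilon).
$$

Gaussian concentration and the exponential Chebyshev inequality show that $A\to\bar A$ in probability. Since $[\langle A^2\rangle]_{\rm av}\le m$, the convergence also holds in mean.

Evaluate $A$ in replica 1 and integrate by parts in $\eta$:

$$
[\langle A\rangle]_{\rm av}=\beta h[\langle R^{kl}_{11}-R^{kl}_{12}\rangle]_{\rm av},\qquad[\langle AR^{kl}_{12}\rangle]_{\rm av}=\beta h\big[\langle R^{kl}_{12}(R^{kl}_{11}+R^{kl}_{12}-2R^{kl}_{13})\rangle\big]_{\rm av}.
$$

Both $A$ and $R_{11}$ may be replaced by their limits. Summing over $k$ and $l$, we obtain

$$
2[\langle R_{12}\cdot R_{13}\rangle]_{\rm av}=[\langle\|R_{12}\|^2\rangle]_{\rm av}+\big\|[\langle R_{12}\rangle]_{\rm av}\big\|^2+o(1).
$$

By Eq. (25), the left side of Eq. (26) therefore tends to $m/2$ times the variance of $d\zeta$. This is positive, since the minimizer is not a point mass. The proof of (B) is complete.

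## V. SHAPE OF THE LINE AND THE GROUND STATE

Put $H(v)=v\hat\chi(v)-\hat q(v)$. Appendix C shows that $\hat\chi$ decreases strictly from 1 to 0. It also shows that $H$ increases strictly from 0 to $1/(m-2)$ if $m\ge3$, and to infinity if $m\le2$.

Since $\hat\chi\le1$, Eq. (7) holds for all $T\ge1$. For $T<1$, define $v_T$ by $\hat\chi(v_T)=T^2$, so that Eq. (7) is equivalent to $v\ge v_T$. The self-consistent value of $v$ increases strictly with $h$, and equals $v_T$ when $h^2=H(v_T)$. The AT line is therefore the curve

$$
T^2=\hat\chi(v),\qquad h_{AT}^2=H(v),\qquad0<v<\infty. \tag{27}
$$

So $h_{AT}$ is positive and strictly decreasing in $T$. For small $v$ we have $\hat\chi\simeq1-2v$ and $H\simeq4v^3/(m+2)$. This gives $h_{AT}^2\simeq4(1-T)^3/(m+2)$, in agreement with SY. The limit of $H$ at large $v$ reproduces their zero-temperature field.

We turn to the ground state. Moving every spin by at most $\delta$ changes $\mathcal H$ by at most $cN\delta$, where $c$ is controlled by the norm of the matrix $J_{ij}$ and by $N^{-1}\sum_i|h_i|$, and so has bounded mean. The entropy per spin of such a neighborhood depends only on $\delta$ and $m$. It follows that the limit $e$ exists, with $-e=\lim_{\beta\to\infty}F/\beta$.

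Next, $\phi(\beta x)/\beta$ increases to $\sqrt m|x|$, and the minimizing point mass tends to 1 as $\beta\to\infty$. Thus

$$
F_{RS}/\beta\to\sqrt{m(1+h^2)}\,[|z|]_z\equiv-e_{RS},
$$

and $e_{RS}$ is the right side of Eq. (11). Since $F\le F_{RS}$, this proves the inequality. If $m\ge3$ and $h^2\ge1/(m-2)$, then Eq. (7) holds at every temperature, so $e=e_{RS}$.

In the remaining cases, take $\zeta=\epsilon/\beta$ on $[t_0,1)$ and $\zeta=0$ before $t_0$. Let $B_t$ be a standard Brownian motion in $\mathbb R^m$ started from zero at time $-h^2$. Equations (9) and (10) give

$$
-e\le\frac1\epsilon\mathbb E\ln\mathbb E\big(e^{\epsilon\sqrt m|B_1|}\,\big|\,B_{t_0}\big)-\frac{m\epsilon}{4}(1-t_0^2)=-e_{RS}+\frac{m\epsilon}{2}\int_{t_0}^1\big(\kappa_0(t)-t\big)dt+o(\epsilon).
$$

Here $\kappa_0(t)=\mathbb E\,\big|\mathbb E(B_1/|B_1|\,\big|\,B_t)\big|^2$, and we have expressed the conditional variance of $|B_1|$ through its martingale representation.

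The Hermite expansion of $z/|z|$ gives

$$
\kappa_0(t)=\sum_nc_n\Big(\frac{t+h^2}{1+h^2}\Big)^n,\qquad c_n\ge0,\qquad\sum_nc_n=1.
$$

For $m\ge3$, $\sum_nnc_n=[\|\nabla(z/|z|)\|^2]_z=(m-1)/(m-2)$. For $m\le2$ this sum is infinite, because $z/|z|$ has no square-integrable weak gradient. In the cases under consideration, then, $\kappa_0'(1^-)>1$, so $\kappa_0(t)<t$ just below 1. Taking $t_0$ near 1 and $\epsilon$ small gives $e>e_{RS}$, which completes the proof of (C).

## VI. CONCLUSIONS

The instability line of SY is the exact boundary of the RS phase for any number of spin components. The same line marks the failure of the RS free energy and the onset of an extensive spin glass susceptibility. The self-overlap is isotropic on both sides of it, so, unlike the Potts glass, the model needs no constraint or correction term to be described by a scalar Parisi function. For Heisenberg spins with $h\ge J$, the ground state energy per spin is exactly $-\sqrt{24(J^2+h^2)/\pi}$.

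We have not proved the SY formula for the finite value of $\chi_{SG}$ above the line, and our argument requires the fields to be Gaussian. Nor have we determined the form of the minimizer below the line, which Lopatto [20] has recently done for Ising spins in a uniform field. Equation (10) reduces the corresponding question for vector spins to a radial equation in one variable.

## APPENDIX A: PROPERTIES OF THE PARISI EQUATION

The facts collected here are versions of standard ones [21,22]. We give the derivations because Eq. (15) is degenerate.

For a step function $\zeta$, the Cole–Hopf transformation solves Eq. (15). The solution is smooth and convex in $x$, even in each coordinate, and satisfies $|\nabla\Phi|\le\sqrt m$. Let $\mathcal A$ be the generator of the process in Eq. (20), and let $P_t$ project onto the components with $t_k\le t$. Differentiating Eq. (15) gives

$$
(\partial_t+\mathcal A)\nabla\Phi=0,\qquad(\partial_t+\mathcal A)\nabla^2\Phi=-\beta^2\zeta\,\nabla^2\Phi\,P_t\,\nabla^2\Phi.
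$$

The first equation says that $\nabla\Phi$ is a bounded martingale along the process. Hence $\beta^2\mathbb E\int\|P_t\nabla^2\Phi\|^2dt\le m$ from any starting point. The second then bounds $\nabla^2\Phi$. Each higher derivative satisfies a linear equation whose coefficients are bounded in terms of lower ones, and is bounded by Gronwall's inequality. These bounds are uniform in $\zeta$ and in bounded $\mathbf t$.

Take two sets of parameters, marking the second by a tilde, and let $e_k(s)$ be the indicator of $s\ge t_k$. Subtracting the two equations and applying Itô's formula gives

$$
(\tilde\Phi-\Phi)(t,x)=\frac{\beta^2}{2}\sum_k\mathbb E\int_t^1\Big\{(\tilde e_k-e_k)\partial_k^2\Phi+(\tilde e_k\tilde\zeta-e_k\zeta)(\partial_k\Phi)^2\Big\}(s,\tilde X_s)\,ds, \tag{A1}
$$

where $\tilde X_t=x$ and

$$
d\tilde X^k=\tilde e_k\big(\tfrac12\beta^2\tilde\zeta\,\partial_k(\Phi+\tilde\Phi)\,ds+\beta\,dW^k\big).
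$$

Thus $\Phi$ is Lipschitz in $(\mathbf t,\zeta)\in\mathbb R^m\times L^1$, uniformly in $(t,x)$. By interpolation with the derivative bounds, all its spatial derivatives are continuous in the parameters too. This defines $\Phi$ for general $\zeta$, with the same properties.

Let the parameters change by $\epsilon\dot t_k$ and $\epsilon\dot\zeta$, up to $o(\epsilon)$ in $\mathbb R^m\times L^1$. As $\epsilon\downarrow0$, $\tilde X\to X$ by Gronwall's inequality. By evenness, $\partial_k\Phi(t,X_t)=0$ for $t\le t_k$. Equation (A1) therefore yields

$$
\dot V=\frac{\beta^2}{2}\Big\{\int_0^1\dot\zeta\;\mathbb E|\nabla\Phi(t,X_t)|^2dt-\sum_k\dot t_k\,\mathbb E\,\partial_k^2\Phi(t_k,X_{t_k})\Big\}. \tag{A2}
$$

Finally, in the isotropic case, Itô's formula and completing the square give the representation of Auffinger and Chen [21],

$$
V_0(\zeta)=\sup_M\mathbb E\Big[\phi\Big(\beta^2\int_0^1\zeta M_t\,dt+\beta(W_1-W_{-h^2})\Big)-\frac{\beta^2}{2}\int_0^1\zeta|M_t|^2dt\Big],
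$$

where $M$ runs over adapted processes with $|M_t|\le\sqrt m$. Each term of the supremum is convex in $\zeta$, so $\mathcal P$ is convex.

## APPENDIX B: COMPARISON OF RADIAL DIFFUSIONS

Here we prove that the right side of Eq. (21) is positive. We drop the label $\theta$, so that $a=\min t_k<0$ and $b=\max t_k>a$. Let $n(t)$ be the number of $k$ with $t_k\le t$. Concavity in $|x|^2$ and Brownian bridges are also used, for other purposes, in the Ising analysis of Ref. [20].

### 1. Radial equations

On the span of the components with $t_k\le t$, write $\Phi(t,x)=U(t,y)$ with $y=r^2=|x|^2$. Then $w=2U'$, where primes denote derivatives in $y$.

For a smooth even function $\psi$ we have $\psi_r/r=\int_0^1\psi_{rr}(\lambda r)\,d\lambda$. Applying this repeatedly shows that $w$ and all its $y$-derivatives are bounded on $[0,\infty)$. By Appendix A, $w\ge0$, $\sqrt y\,w\le\sqrt m$, and $w+2yw'=\Phi_{rr}$ is bounded and nonnegative.

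Define

$$
\mathcal L_d=\beta^2\big(2y\,\partial_y^2+(d+2\zeta yw)\,\partial_y\big).
$$

This is the generator of $|x|^2$ for a $d$-dimensional diffusion with drift $\beta^2\zeta wx$ and noise $\beta\,dW$. In particular, $Y$ has generator $\mathcal L_{n(t)}$. Equation (15) and its first two $y$-derivatives read

$$
\partial_tU+\frac{\beta^2}{2}\big(2yw'+nw+\zeta yw^2\big)=0, \tag{B1}
$$

$$
(\partial_t+\mathcal L_{n+2})\,w=-\beta^2\zeta w^2, \tag{B2}
$$

$$
(\partial_t+\mathcal L_{n+4})\,w'=-2\beta^2\zeta(2w+yw')\,w'. \tag{B3}
$$

Equation (B3) is a linear equation for $w'$ with a bounded potential, and $w'(1,y)<0$ by Appendix C. By the Feynman–Kac formula, $w'<0$ everywhere.

### 2. Adding two components

For $c\ge a$, let $Y^c$ start from zero at time $a$, with dimension $n(t)$ before time $c$ and $n(t)+2$ afterwards. Each of these processes, and $Y$ itself, solves an equation of the form

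$$
dY=2\beta\sqrt Y\,dW+\beta^2\big(d(t)+2\zeta Yw(t,Y)\big)dt
$$

with a scalar Brownian motion $W$. The function $yw$ is Lipschitz and nondecreasing in $y$. If we drive all the processes by the same $W$, the comparison theorem [23, Ch. IX, Thm. 3.7] gives

$$
Y_t\le Y^c_t\le Y^a_t. \tag{B4}
$$

Comparing the drifts, we also have $\mathbb E(Y^a_b-Y_b)\ge2\beta^2(b-a)>0$. Since $w$ is strictly decreasing in $y$, it follows that $\mathbb E\,w(b,Y^a_b)<\mathbb E\,w(b,Y_b)$.

Equation (B2) and Itô's formula now give

$$
\begin{aligned}
w(a,0)&=\mathbb E\,w(b,Y^a_b)+\beta^2\int_a^b\zeta\,\mathbb E\,w(t,Y^a_t)^2dt\\
&<\mathbb E\,w(b,Y_b)+\beta^2\int_a^b\zeta\,\mathbb E\,w(t,Y^a_t)^2dt.
\end{aligned} \tag{B5}
$$

### 3. A Brownian bridge inequality

Fix $k$ and $t>t_k$. We show that

$$
\beta^2(t-t_k)\,\mathbb E\,w(t,Y^{t_k}_t)^2\le\mathbb E\big[(X^k_t)^2\,w(t,Y_t)^2\big]. \tag{B6}
$$

Let $B$ be the process $X$ with its drift removed, and let $\rho=|B|^2$. Let $\rho^+=\rho+|B'|^2$, where $B'$ consists of two further independent components, started at $t_k$ with the same variance rate. For a path $y_s$, put

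$$
L(y)=\exp\int_{[0,t]}\big(U(t,y_t)-U(s,y_s)\big)\,d\zeta(s).
$$

Since $U$ increases with $y$, lowering the path while keeping its endpoint $y_t$ fixed cannot decrease $L$.

The drifts are bounded, so Girsanov's theorem applies. For a driftless process $B$ of dimension $d(s)$ and squared length $y_s$, the logarithm of the density which restores the drift is

$$
\int\zeta w\,B\cdot dB-\frac{\beta^2}{2}\int\zeta^2w^2y_s\,ds.
$$

By Eq. (B1),

$$
dU(s,y_s)=w\,B\cdot dB+\frac{\beta^2}{2}\big((d-n)w-\zeta w^2y_s\big)ds,
$$

and $\int_a^t\zeta\,dU=\ln L$ by Fubini's theorem. The density is therefore $L(\rho)$ for $X$, as in Ref. [7]. For the process with two extra components it is

$$
L(\rho^+)\exp\Big(-\beta^2\int_{t_k}^t\zeta w\,ds\Big)\le L(\rho^+).
$$

Hence

$$
\mathbb E\,w(t,Y^{t_k}_t)^2\le\mathbb E\big[w(t,\rho^+_t)^2L(\rho^+)\big]. \tag{B7}
$$

Now condition on the endpoint of the three-dimensional Brownian motion $(B^k,B')$, and rotate that endpoint to $(r,0,0)$. The three coordinates become independent bridges, ending at $r$, $0$ and $0$. Deleting the last two lowers the path $\rho^+$ without changing its endpoint, so the right side of Eq. (B7) can only increase.

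What remains is the original process $B$, conditioned on $|B^k_t|=r$, except that $r$ has the radial Gaussian law in three dimensions rather than one. The ratio of these two densities is $r^2/(\beta^2(t-t_k))$. The right side of Eq. (B7) is thus at most

$$
\frac{\mathbb E\big[(B^k_t)^2\,w(t,\rho_t)^2L(\rho)\big]}{\beta^2(t-t_k)}=\frac{\mathbb E\big[(X^k_t)^2\,w(t,Y_t)^2\big]}{\beta^2(t-t_k)},
$$

which proves Eq. (B6).

### 4. Positivity of the derivative

Since $w^2$ decreases with $y$, Eq. (B4) allows us to replace $Y^{t_k}$ by $Y^a$ on the left of Eq. (B6). Summing over all $k$ with $t_k<t$ gives

$$
\beta^2D(t)\,\mathbb E\,w(t,Y^a_t)^2\le\mathbb E\big[Y_t\,w(t,Y_t)^2\big].
$$

Substituting into Eq. (B5), we find

$$
w(a,0)<\mathbb E\,w(b,Y_b)+\int_a^b\frac{\zeta(t)}{D(t)}\,\mathbb E\big[Y_t\,w(t,Y_t)^2\big]dt,
$$

which is the required inequality.

## APPENDIX C: SINGLE-SPIN AVERAGES

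Let $f(r)$ be the radial derivative of $\phi$, which is a ratio of modified Bessel functions [3]. In this appendix primes on $f$ and $K$ denote derivatives in $r$. The function $f$ is odd, with $f'>0$, $f'(0)=1$ and $f(\infty)=\sqrt m$. Its concavity is classical, and we include a short proof.

Equation (4) reads $f'+(m-1)f/r+f^2=m$, so

$$
f''+(m-1)(f/r)'+2ff'=0. \tag{C1}
$$

Differentiate again, use $(f/r)''=f''/r-2(f/r)'/r$, and eliminate $(f/r)'$ with Eq. (C1). The result is

$$
f'''+\Big(\frac{m+1}{r}+2f\Big)f''=-2f'^2-\frac{4ff'}{r}<0.
$$

So $r^{m+1}e^{2\phi}f''$ decreases from zero, and $f''<0$ for $r>0$. Consequently $rf'-f<0$. The same equation gives $f'''(0)=-6/(m+2)$.

It follows that $w(1,y)=f(r)/r$ has a strictly negative $y$-derivative for all $y\ge0$. It also follows that

$$
K(r)\equiv\|\nabla^2\phi\|^2=(m-1)(f/r)^2+f'^2
$$

decreases strictly from $m$ to 0. Hence $\hat\chi$ decreases strictly from 1 to 0.

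In the remaining averages, $r=\sqrt v|z|$. The ratio $\hat q(v)/v=m^{-1}[|z|^2(f/r)^2]_z$ also decreases strictly from 1 to 0. For $v>0$ the self-consistency equation is

$$
T^2=\frac{\hat q(v)+h^2}{v}.
$$

It has exactly one positive solution, which increases strictly with $h$, unless $h=0$ and $T\ge1$, in which case $q=0$. This monotonicity also gives the sign of $p-\hat q(\beta^2(p+h^2))$ used in Sec. IV A.

Next we differentiate $H$. The heat equation and Eq. (4) give

$$
m\frac{d\hat q}{dv}=[K-2f^2f']_z,\qquad mv\frac{d\hat\chi}{dv}=\frac12[rK']_z.
$$

By Eq. (C1), $\frac12rK'=f''(rf'-f)-2f^2f'$. Therefore

$$
m\frac{dH}{dv}=\big[f''\,(rf'-f)\big]_z>0.
$$

Finally,

$$
mv\hat\chi(v)=\Big[\frac{(m-1)f^2+(rf')^2}{|z|^2}\Big]_z.
$$

Here $0\le rf'\le f\le\sqrt m$, and $rf'\to0$ at large $r$ because $f$ is bounded and concave. For $m\ge3$, dominated convergence and $[|z|^{-2}]_z=1/(m-2)$ give $v\hat\chi\to(m-1)/(m-2)$. Since $\hat q\to1$, we get $H(\infty)=1/(m-2)$. For $m=2$, Fatou's lemma gives $H(\infty)=\infty$. For $m=1$ the same holds because $\hat\chi=[\cosh^{-4}(\sqrt vz)]_z$ is of order $v^{-1/2}$.
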